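\documentclass{amsart}
\usepackage{amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{TheoAi}{Theorem A1}
\newtheorem*{TheoAii}{Theorem A2}
\newtheorem*{TheoBi}{Theorem B1}
\newtheorem*{TheoBii}{Theorem B2}
\newtheorem*{TheoBiii}{Theorem B3}
\newtheorem*{TheoC}{Theorem C}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\RR}{\mathcal{R}_\Theta}
\newcommand{\G}{\mathrm{G}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\mean}[1]{\frac{1}{|#1|}\int_{#1}}
\newcommand{\dem}{\noindent{\bf Proof. }}
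\newcommand{\demof}[1]{\noindent{\bf Proof of #1. }}
\newcommand{\fin}{\hspace*{\fill}$\square$\vskip0.2cm}

\begin{document}

\title[Algebraic CZ theory at the weak $L_1$ endpoint]{Algebraic Calder\'on-Zygmund theory \\ at the weak $L_1$ endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a weak type $(1,1)$ theorem for singular integrals on arbitrary semifinite von Neumann algebras. The hypothesis is a localized form of the BMO estimate of Junge, Mei, Parcet and Xia, and an example shows that their conditions alone do not suffice. No metric, filtration or semigroup regularity is required. The proof replaces the Calder\'on-Zygmund decomposition by a maximum principle and a contraction argument. We apply it to cocycle multipliers on discrete groups, pseudodifferential operators on quantum Euclidean spaces and imaginary powers of Markov generators. By a separate argument, we show that H\"ormander's condition on a scalar kernel gives the weak type $(1,1)$ for operator-valued functions. This answers a question of Parcet which had been settled only for convolution kernels.
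\end{abstract}

\maketitle

\addtolength{\parskip}{+0.8ex}

\section*{\bf Introduction}

An $L_2$-bounded singular integral with a smooth kernel has two endpoint estimates. It maps $L_\infty$ to BMO, and it maps $L_1$ to $L_{1,\infty}$. Junge, Mei, Parcet and Xia \cite{JMPX} carried the first one over to general semifinite von Neumann algebras. Their main result \cite[Theorem A2]{JMPX} assumes a Markov metric with certain algebraic and analytic properties, and it yields $L_p$ bounds when the underlying semigroup is regular. As they observe in \cite[Remark 4.2 D]{JMPX}, their methods do not reach the second endpoint. The purpose of this paper is to obtain it.

Recent progress on weak type inequalities has taken place mainly in three settings.

\noindent\textbf{A) Operator-valued functions.} Parcet \cite{Pa} proved the weak type $(1,1)$ on $L_\infty(\R^n)\bar\otimes\M$ for scalar Lipschitz kernels, and asked whether H\"ormander's condition is enough. The proof was simplified in \cite{Ca} and the smoothness was lowered in \cite{CCP,LX}. Hong, Wang, Wang and Xu \cite{HWWX} answered the question for convolution kernels, with maximal estimates and applications by transference. They left general kernels open.

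\noindent\textbf{B) Matrix algebras.} Tian \cite{Ti} proved the weak type form of the H\"ormander-Mikhlin-Schur theorem. As in A), the argument depends on Cuculescu's projections \cite{Cu} for an explicit filtration.

\noindent\textbf{C) Commutative nondoubling spaces.} The obstacle decomposition of Ouyang, Spector and Stockdale \cite{OSS} gives weak type bounds for Riesz transforms with no geometric assumptions, see also \cite{CJLL}.

We know of no earlier weak type Calder\'on-Zygmund theorem for general von Neumann algebras, where there is no natural filtration to work with.

\begin{center}\emph{Weak type extrapolation}\end{center}

Let $(\M,\tau)$ be a semifinite von Neumann algebra with a n.s.f.\ trace. An \emph{averaging family} is a sequence $(R_k)_{k\in\Z}$ of normal completely positive unital (cpu) maps on $\M$ which are uniformly bounded on $L_1(\M)$ and satisfy $R_kx\to x$ in $L_2(\M)$ as $k\to+\infty$. Examples are the averages over balls of radius $2^{-k}$, a filtration, or any Markov semigroup at the times $2^{-k}$. With $|x|^2=x^*x$, put
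$$L_2^\circ=\Big\{x\in L_2(\M):\lim_{k\to-\infty}\|R_kx\|_2=0\Big\},$$
$$\osc_k(x)=R_k|x|^2-|R_kx|^2+|R_kx-R_{k-1}x|^2 .$$
This oscillation is modeled on the metric BMO norm of \cite{JMPX}. Given an operator $T$ on $L_2(\M)$, we write $T^*$ for its adjoint and $T^\dag x=T(x^*)^*$.

\begin{TheoAi}
Let $0<\rho<1$ and let $T:L_2(\M)\to L_2^\circ$ have norm at most $c$. Assume that $S=T$ and $S=T^\dag$ both satisfy
\begin{equation}\tag{Loc}\label{Loc}
\osc_k(Sx)\,\le\,c^2\sum_{j\ge0}\rho^jR_{k-j}|x|^2\qquad\mbox{for }k\in\Z,\ x\in L_2(\M).
\end{equation}
Then, with $C_\rho$ depending only on $\rho$,
$$\|T^*f\|_{1,\infty}\le C_\rho\,c\,\|f\|_1\qquad\mbox{for }f\in L_1(\M)\cap L_2(\M).$$
\end{TheoAi}

If the right side of \eqref{Loc} is replaced by $\|x\|_\infty^2$, we get a BMO estimate of the kind obtained in \cite{JMPX}. Condition \eqref{Loc} also records which averages of $|x|^2$ are responsible for the oscillation. It is an operator form of the sharp function estimate of C\'ordoba and Fefferman \cite{CF}, and it is checked by the usual splitting into local and far parts. Mei \cite{Me} has recently proved such inequalities for one-dimensional Fourier and Schur multipliers, as a route to BMO bounds. Theorem A1 needs no Markov metric and none of the algebraic or analytic conditions of \cite{JMPX}. By Marcinkiewicz interpolation it also gives the $L_p$-boundedness of $T$ for $2\le p<\infty$, with no regularity assumption.

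Theorem A1 follows from a criterion in which no averages appear. Call $T$ \emph{hermitian} when $T=T^\dag$. We say that a hermitian $T$ satisfies the \emph{maximum principle} when every self-adjoint $\phi\in\M\cap L_2(\M)$ obeys
\begin{equation}\tag{Max}\label{Max}
\phi^2\le(\1-T\phi)^2\quad\Longrightarrow\quad T\phi\le\1 .
\end{equation}

\begin{TheoAii}
Let $T$ be a hermitian contraction on $L_2(\M)$ which satisfies \eqref{Max}. Then $\|T^*f\|_{1,\infty}\le C\|f\|_1$ for $f\in L_1(\M)\cap L_2(\M)$, with $C$ an absolute constant.
\end{TheoAii}

The proof does not decompose $f$. We construct a test operator $\phi$ such that $T\phi$ is bounded above and $\phi$ is close to a multiple of a spectral projection of $T^*f$. It solves a nonlinear equation which forces the left side of \eqref{Max}. The noncommutative difficulty is that the solution may overlap the part of the spectrum where $T^*f$ is very large and has the wrong sign. We prevent this with a weight, and we choose a cutoff for which the equation is a contraction in the weighted norm. The dual view of weak type inequalities goes back to Davie and {\O}ksendal \cite{DO}. Nonlinear cutoffs which produce bounded solutions are familiar from Jones \cite{Jo} and Bourgain-Brezis \cite{BB}. The weight comes from Rubio de Francia's algorithm \cite{RdF} and a factorization argument in the manner of \cite{LP}.

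One would like the weak type $(1,1)$ for every algebraic Calder\'on-Zygmund operator of \cite{JMPX}. Proposition \ref{Sharp} shows that this is false, already on the real line. It also shows that $\rho^j$ cannot be replaced in \eqref{Loc} by the summable sequence $(1+j)^{-2}$. We do not determine the optimal decay between these two.

\begin{center}\emph{Applications}\end{center}

\noindent\textbf{Group von Neumann algebras.} Let $\G$ be a discrete group. Consider a cocycle $b:\G\to\R^n$, so that $b(gh)=b(g)+\alpha_gb(h)$ for an orthogonal representation $\alpha$. Fix a smooth partition of unity $\chi_l=\chi(2^{-l}\cdot)$ on $\R^n\setminus\{0\}$, with $\chi\ge0$ radial and supported in an annulus. A function $\tilde m$ is a \emph{H\"ormander symbol} when $\sup_l\|\chi\,\tilde m(2^l\cdot)\|_{H^\nu}<\infty$ for some $\nu>n/2$.

\begin{TheoBi}
Let $m:\G\to\mathbb{C}$ be constant on $\{b=0\}$. Assume that elsewhere $m(g)=m_1(b(g))=m_2(b(g^{-1}))$ for two H\"ormander symbols $m_1,m_2$. Then the multiplier $\lambda(g)\mapsto m(g)\lambda(g)$ is of weak type $(1,1)$ on $\mathcal{L}(\G)$.
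\end{TheoBi}

The corresponding BMO and $L_p$ theory was developed in \cite{JMP}. The group need not be amenable and $\alpha$ need not be trivial. If $m_1$ is radial, or just $\alpha$-invariant, one may take $m_2(\xi)=m_1(-\xi)$.

\noindent\textbf{Quantum Euclidean spaces.} Let $\RR$ be a quantum Euclidean space, with its unitaries $\lambda_\Theta(\xi)$ and derivations $\partial_\Theta$, see \cite{GJP}. A symbol $a:\R^n\to\RR$ defines the pseudodifferential operator
$$\Psi_a\Big(\int_{\R^n}\widehat x(\xi)\lambda_\Theta(\xi)\,d\xi\Big)=\int_{\R^n}\widehat x(\xi)\,a(\xi)\lambda_\Theta(\xi)\,d\xi .$$
We write $a\in S^0_{1,1}$ when $\|\partial_\Theta^\beta\partial_\xi^\alpha a(\xi)\|\lesssim(1+|\xi|)^{|\beta|-|\alpha|}$ for $|\alpha|\le n+1$ and $|\beta|\le1$.

\begin{TheoBii}
Let $T$ be bounded on $L_2(\RR)$. If $T$ and $T^\dag$ are pseudodifferential operators with symbols in $S^0_{1,1}$, then $T$ and $T^*$ are of weak type $(1,1)$.
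\end{TheoBii}

These are nonconvolution operators. The results of \cite{GJP} and \cite[Theorem B1]{JMPX} in this setting are BMO and $L_p$ estimates, the latter also under two-sided assumptions.

\noindent\textbf{Markov semigroups.} Let $(e^{-tA})_{t\ge0}$ be a Markov semigroup on $(\M,\tau)$, that is, a weak-$*$ continuous semigroup of normal $\tau$-symmetric cpu maps. Put $P_t=e^{-t\sqrt A}$ and $V_t(x)=P_t|x|^2-|P_tx|^2$. We use the semigroup form of the condition $\Gamma_2\ge0$,
\begin{equation}\tag{Cur}\label{Cur}
V_t(P_sx)\le P_sV_t(x)\qquad\mbox{for }s,t>0.
\end{equation}

\begin{TheoBiii}
Assume \eqref{Cur} and let $\gamma\in\R$. Then $A^{i\gamma}$, defined as $0$ on $\ker A$, is of weak type $(1,1)$ with a constant depending only on $\gamma$. This applies to every Markov semigroup of Fourier multipliers on a discrete group.
\end{TheoBiii}

For instance, $\lambda(g)\mapsto|g|^{i\gamma}\lambda(g)$ is of weak type $(1,1)$ on free groups, uniformly in the number of generators. The BMO estimates for these operators are in \cite{JM,FMS}.

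\noindent\textbf{H\"ormander's condition.} For scalar kernels acting on operator-valued functions, the model of \cite[Section 4.1]{JMPX}, no rate of decay is needed. The following theorem answers Parcet's question \cite[Remark 5.5]{Pa} for general kernels. Its proof is independent of Theorem A1.

\begin{TheoC}
Let $T$ be bounded on $L_2(\R^n)$, with a kernel $k$ which is locally integrable off the diagonal. That is, $Tu(x)=\int k(x,y)u(y)\,dy$ for a.e.\ $x\notin\operatorname{supp}u$ when $u$ is bounded and compactly supported. Assume that
$$H=\operatorname*{ess\,sup}_{y,y'}\int_{|x-y|\ge2|y-y'|}|k(x,y)-k(x,y')|\,dx<\infty .$$
Then $T\otimes id$ is of weak type $(1,1)$ on $L_\infty(\R^n)\bar\otimes\M$ for every semifinite $\M$, with constant at most $C_n(\|T\|_{2\to2}+H)$.
\end{TheoC}

\section{\bf Local oscillations}

\subsection{Measurable operators}

We abbreviate $L_p=L_p(\M)$ and compute in the $*$-algebra of $\tau$-measurable operators, see \cite{FK,PX}. In this algebra the square root preserves order, and inversion reverses it on operators $\ge\1$. We write $\tau\{a>t\}$ for $\tau(1_{(t,\infty)}(a))$, so that $\|y\|_{1,\infty}=\sup_{t>0}t\,\tau\{|y|>t\}$. For $a$ self-adjoint and $b\ge0$ we have
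\begin{equation}\label{Index}
a\ge-b\quad\Longrightarrow\quad\tau\{a<0\}\le\tau\{b>0\}.
\end{equation}
Indeed, $e=1_{(-\infty,0)}(a)\wedge1_{\{0\}}(b)$ satisfies $ea_-e=-eae\le0$. Hence $e=0$, and $1_{(-\infty,0)}(a)$ is subequivalent to the support of $b$.

The maps of an averaging family extend to positive maps on $L_1+\M$, with uniformly bounded norms. By the Kadison-Schwarz inequality, $\osc_k$ is a quadratic form on $L_2$ with values in the positive cone of $L_1$. In particular
\begin{equation}\label{Quad}
\osc_k(x+y)\le2\osc_k(x)+2\osc_k(y).
\end{equation}
Both sides of \eqref{Loc} are continuous from $L_2$ to $L_1$. Thus it suffices to check \eqref{Loc} on a dense subspace, and the condition passes to strong limits. The next lemma often makes the last term of $\osc_k$ redundant.

\begin{lemma}\label{Means}
If $R,R'$ are cpu maps and $\kappa R-R'$ is completely positive, then
$$|R'x-Rx|^2\le\kappa\big(R|x|^2-|Rx|^2\big).$$
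\end{lemma}

\dem The expression $\Phi(x^*x)-\Phi(x)^*g-g^*\Phi(x)+g^*\Phi(\1)g$ is linear in $\Phi$ and positive when $\Phi$ is completely positive. For unital $\Phi$ it equals $\Phi|x|^2-|\Phi x|^2+|\Phi x-g|^2$. Take $\Phi=\kappa R-R'$ and $g=Rx$. \fin

\subsection{The maximum principle}

We now show that \eqref{Loc} with a small constant implies \eqref{Max}. The point is that the averages of $\1-T\phi$ change by only a fraction of their size from one scale to the next, so they cannot change sign.

\begin{proposition}\label{MaxP}
Let $T:L_2\to L_2^\circ$ be hermitian and satisfy \eqref{Loc} with $c\le1/(3B)$, where $B=2(1-\rho^{1/4})^{-2}$. Then $T$ satisfies \eqref{Max}.
\end{proposition}

\dem Let $h=T\phi$ and $\eta=\1-h$, and assume $\phi^2\le\eta^2$. Put $a_k=R_k\eta$ and $d_k=a_k-a_{k-1}$. Since the $R_k$ are unital and positive,
\begin{equation}\label{OscEta}
\osc_k(h)=R_k(\eta^2)-a_k^2+d_k^2\le c^2\sum_{i\ge0}\rho^iR_{k-i}(\eta^2).
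\end{equation}
Fix $k$ and let $\theta=\rho^{1/4}$. The series
$$U=\sum_{j\ge0}\theta^{2j}R_{k-j}(\eta^2),\qquad Z=\sum_{j\ge0}\theta^{2j}\osc_{k-j}(h)$$
converge in $L_1+\M$. Summing \eqref{OscEta} gives $Z\le c^2(1-\theta^2)^{-1}U\le c^2BU$. On the other hand $a_{k-j}=a_k-\sum_{0\le i<j}d_{k-i}$, so operator convexity of the square gives
$$a_{k-j}^2\le2a_k^2+\frac2{1-\theta}\sum_{0\le i<j}\theta^{i-j}d_{k-i}^2 .$$
Multiplying by $\theta^{2j}$ and summing, we get
$$\sum_{j\ge0}\theta^{2j}a_{k-j}^2\le Ba_k^2+B\sum_{i\ge0}\theta^{2i}d_{k-i}^2 .$$
Add $\sum_j\theta^{2j}(R_{k-j}(\eta^2)-a_{k-j}^2)$ to both sides to obtain $U\le B(a_k^2+Z)$. Therefore $Z\le\frac19(a_k^2+Z)$, and in particular $4d_k^2\le4Z\le a_k^2$.

Since $a_k^2\le2a_{k-1}^2+2d_k^2$, it follows that $d_k^2\le a_{k-1}^2$. Taking square roots,
$$a_k\ge a_{k-1}-|d_k|\ge a_{k-1}-|a_{k-1}|=-2(a_{k-1})_- .$$
By \eqref{Index}, the sequence $\tau\{a_k<0\}=\tau\{R_kh>1\}$ is nonincreasing in $k$. It is at most $\|R_kh\|_2^2$, which tends to $0$ as $k\to-\infty$. So it vanishes identically and $R_kh\le\1$ for all $k$. Letting $k\to+\infty$ gives $h\le\1$. \fin

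\subsection{The need for localization}

Let $\M=L_\infty(\R)$ and let $R_kx(s)$ be the average of $x$ over $(s-2^{-k},s+2^{-k})$. Define
$$\beta_N(s)=\min\big\{N,\log\big(1+\log_+(1/|s|)\big)\big\},\qquad T_Nx=\Big(\int_0^1x\Big)\beta_N .$$

\begin{proposition}\label{Sharp}
The weak type $(1,1)$ norm of $T_N^*$ is at least $N$. However, the following hold with constants independent of $N$.
\begin{itemize}
\item[i)] $T_N$ and $T_N^*$ are algebraic Calder\'on-Zygmund operators for the Euclidean Markov metric of \cite[Section 2.4]{JMPX}.
\item[ii)] $\osc_k(T_Nx)\lesssim\sum_{j\ge0}(1+j)^{-2}R_{k-j}|x|^2$.
\end{itemize}
\end{proposition}

\dem We have $T_N^*f=(\int f\beta_N)1_{[0,1]}$. The first claim follows by taking $f\ge0$ supported where $\beta_N=N$.

The quadratic mean oscillation of $\beta_N$ on an interval of length $\ell\le4$ is at most a constant times $L=(1+|\log\ell|)^{-1}$. Indeed, if the interval is within distance $\sqrt\ell$ of the origin, then on it $\beta_N$ is an $O(L)$-Lipschitz function of $\log|s|\in\mathrm{BMO}$. Otherwise $|\beta_N'|\le\ell^{-1/2}$ on the interval.

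Hence $T_N$ and $T_N^*$ are uniformly bounded on $L_2$ and from $L_\infty$ to BMO. This gives i). The boundedness and size conditions of \cite{JMPX} follow from the $L_2$ bound and the smoothness conditions from the BMO bound, because the factor $\gamma_{j,t}^2$ allowed there is the ratio of the volumes of the balls involved.

For $k\ge0$ we have $\osc_k(\beta_N)\lesssim(1+k)^{-2}1_{[-3,3]}$, and $|\int_0^1x|^2\lesssim R_{-2}|x|^2$ on $[-3,3]$. For $k<0$ we have $\osc_k(\beta_N)\lesssim2^k$, and $|\int_0^1x|^2\lesssim2^{-k}R_{k-2}|x|^2$ on its support. This gives ii). \fin

\section{\bf Algebraic weak type theory}

Until the end of the proof of Theorem A2, $T$ is a hermitian contraction on $L_2$ satisfying \eqref{Max}. Note that $sT$ also satisfies \eqref{Max} for $-1\le s\le1$, as we see by applying the condition to $s\phi$. Let $\A$ be the self-adjoint part of $\M\cap L_2$. A \emph{weight} is an operator $D\ge\1$ with $D-\1\in L_2$. For self-adjoint $x$ we put
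$$\|x\|_D=\|D^{1/2}x\|_2=\tau(xDx)^{1/2},$$
which is finite on $\A$.

\subsection{A nonlinear correction}

\begin{proposition}\label{Corr}
Let $D$ be a weight and $K\ge1$, with $\|Tx\|_D\le K\|x\|_D$ for $x\in\A$. Let $v\in\A$ satisfy $\|v\|_\infty\le1$ and $Dv=v$, and let $0<\varepsilon\le\frac13$. Then there is $\phi\in\A$ such that
\begin{itemize}
\item[i)] $-D^{-1}\le4\phi\le D^{-1}$,
\item[ii)] $T\phi\le(2K/\varepsilon)\1$,
\item[iii)] $\|\phi-\frac14v\|_2\le\varepsilon\|v\|_2$ and $\|\phi-\frac14v\|_1\le\varepsilon\|v\|_2^2$.
\end{itemize}
\end{proposition}

\dem Given a self-adjoint measurable operator $\psi$, define
$$X=D^{1/2}\psi,\qquad a=\1+X^*X,\qquad b=b(\psi)=\psi a^{-1}.$$
By polar decomposition, $\|Xa^{-1}\|_\infty\le\frac12$ and $\|Xa^{-1}X^*\|_\infty\le1$. Since $D^{1/2}b=Xa^{-1}$ and $bb^*=\psi a^{-2}\psi$, we get
\begin{equation}\label{bBounds}
\|b\|_\infty\le\|D^{1/2}b\|_\infty\le\tfrac12,\qquad bb^*\le\tfrac14D^{-1},\qquad bb^*\le\psi^2 .
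\end{equation}
Let $X',a',b'$ correspond to $\psi'$ and put $\Delta=X-X'$. Then $a-a'=\Delta^*X+X'^*\Delta$, and the resolvent identity gives
$$D^{1/2}(b-b')=\Delta a^{-1}-(X'a'^{-1})\Delta^*(Xa^{-1})-(X'a'^{-1}X'^*)\Delta a^{-1}.$$
Consequently
\begin{equation}\label{bLip}
\|b-b'\|_2\le\|D^{1/2}(b-b')\|_2\le3\|\psi-\psi'\|_D .
\end{equation}
We also have
\begin{equation}\label{Diff}
bvb^*-b'vb'^*=(b-b')vb^*+b'v(b-b')^*,
\end{equation}
so \eqref{bBounds} and \eqref{bLip} yield $\|bvb^*-b'vb'^*\|_D\le3\|\psi-\psi'\|_D$.

The set $\mathcal B=\{\phi\in\A:\|\phi\|_\infty\le1\}$ is complete for $\|\cdot\|_D$. Indeed, a Cauchy sequence $\phi_i$ has an $L_2$-limit $\phi\in\mathcal B$, and $D^{1/2}\phi_i$ converges in $L_2$ to its limit in measure, which is $D^{1/2}\phi$. Let $s=\varepsilon/(2K)$ and define $F:\mathcal B\to\mathcal B$ by
$$F(\phi)=b(\1-sT\phi)\,v\,b(\1-sT\phi)^* .$$
Its Lipschitz constant is at most $3sK\le\frac12$, so it has a fixed point $\phi=bvb^*$, with $b=b(\1-sT\phi)$.

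Assertion i) follows from \eqref{bBounds}. So does $\phi^2\le bb^*\le(\1-sT\phi)^2$, and the maximum principle for $sT$ gives ii). Finally, let $b_0=b(\1)=(\1+D)^{-1}$. Since $Dv=v$, we have $F(0)=b_0vb_0=\frac14v$. Hence $\|\phi\|_D\le2\|F(0)\|_D=\frac12\|v\|_2$, and \eqref{bLip} gives
$$\|b-b_0\|_2\le3sK\|\phi\|_D\le\varepsilon\|v\|_2 .$$
Now iii) follows from \eqref{Diff} with $b'=b_0$ and H\"older's inequality. \fin

\subsection{Weights}

We first use Proposition \ref{Corr} with the trivial weight. The resulting $L_4$ bound will produce all the other weights we need.

\begin{lemma}\label{L4}
$T$ is bounded on $L_4$, with an absolute bound.
\end{lemma}

\dem Take $D=\1$, $K=1$ and $\varepsilon=1/32$. After rescaling, every $v\in\A$ has an approximant $\Phi\in\A$ with
$$\|\Phi\|_\infty\le\|v\|_\infty,\qquad T\Phi\le256\|v\|_\infty\1,\qquad\|v-\Phi\|_2\le\tfrac18\|v\|_2 .$$
Apply this to $v_0=v$ and then successively to $v_{j+1}=v_j-\Phi_j$. We get $v=\sum_j\Phi_j$ in $L_2$, with $T\Phi_j\le256\cdot2^j\|v\|_\infty\1$ and $\|\Phi_j\|_2\le2\cdot8^{-j}\|v\|_2$. Therefore
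$$\|(T\Phi_j)_+\|_6\le\|(T\Phi_j)_+\|_\infty^{2/3}\|T\Phi_j\|_2^{1/3}\lesssim2^{-j/3}\|v\|_\infty^{2/3}\|v\|_2^{1/3}.$$
Since $Tv\le\sum_j(T\Phi_j)_+$, compression by the support of $(Tv)_+$ bounds $\|(Tv)_+\|_6$ by the sum of these norms. The same applies to $-v$, and so
$$\|Tv\|_6\lesssim\|v\|_\infty^{2/3}\|v\|_2^{1/3}.$$
This extends to all $v\in\M\cap L_2$ by taking real and imaginary parts. It says that $T$ maps $(L_2,\M)_{2/3,1}=L_{6,1}$ to $L_6$. We conclude by real interpolation, since $(L_2,L_{6,1})_{3/4,4}=(L_2,L_6)_{3/4,4}=L_4$, see \cite{PX}. \fin

\begin{lemma}\label{Weights}
There is an absolute constant $K\ge1$ with the following property. For every positive $Y\in L_2$ there is a weight $D\ge Y$ such that
$$\tau\{D>1\}\le4\|Y\|_2^2\qquad\mbox{and}\qquad\|Tx\|_D\le K\|x\|_D\quad\mbox{for }x\in\A .$$
\end{lemma}

\dem For finitely many self-adjoint $x_i\in L_4$ and independent random signs $\epsilon_i$,
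$$\Big\|\sum_ix_i^2\Big\|_2^2\le\mathbb{E}\,\Big\|\sum_i\epsilon_ix_i\Big\|_4^4\le3\Big\|\sum_ix_i^2\Big\|_2^2 .$$
The first inequality is Jensen's. The second follows by expanding and using $|\tau(x_ix_jx_ix_j)|\le\tau(x_i^2x_j^2)$. By Lemma \ref{L4}, there is an absolute $K_1\ge1$ with
$$\sum_i\tau\big(Y(Tx_i)^2\big)\le K_1^2\|Y\|_2\Big\|\sum_ix_i^2\Big\|_2=K_1^2\max_{Y'\in\mathcal K}\sum_i\tau(Y'x_i^2)$$
for $x_i\in\A$. Here $\mathcal K=\{Y'\ge0:\|Y'\|_2\le\|Y\|_2\}$, which is convex and weakly compact. The functions
$$Y'\mapsto\sum_i\Big[K_1^2\tau(Y'x_i^2)-\tau\big(Y(Tx_i)^2\big)\Big]$$
form a convex cone of continuous affine functions on $\mathcal K$, each with a nonnegative maximum. By the minimax theorem they are all nonnegative at a single $Y'\in\mathcal K$. That is, $\tau(Y(Tx)^2)\le K_1^2\tau(Y'x^2)$ for every $x\in\A$.

Put $Y_0=Y$, $Y_{j+1}=Y_j'$ and $W=\sum_{j\ge0}2^{-j}Y_j$. Then
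$$W\ge Y,\qquad\|W\|_2\le2\|Y\|_2,\qquad\tau\big(W(Tx)^2\big)\le2K_1^2\tau(Wx^2).$$
Define $D=\max\{1,W\}$ by functional calculus. It is a weight, it dominates $Y$, and $\tau\{D>1\}\le\|W\|_2^2$. Since $D\le\1+W\le2D$, we may take $K=2K_1$. \fin

\subsection{Weak type extrapolation}

\demof{Theorem A2} It suffices to consider $f\ge0$, so that $y=T^*f$ is self-adjoint. Fix $t_0>0$ and let
$$N=\sup_{t\ge t_0}t\,\tau\{|y|>t\},$$
which is finite because $y\in L_2$. We shall prove $N\le C\|f\|_1$ with $C$ independent of $t_0$, and we may assume $N>0$. Choose $t_1\ge t_0$ with $t_1\tau\{|y|>t_1\}\ge N/2$. After dividing $f$, $y$ and $N$ by $t_1$, we have
$$\tau\{|y|>1\}\ge N/2\qquad\mbox{and}\qquad\tau\{|y|>t\}\le N/t\quad\mbox{for }t\ge1 .$$
Integration of the distribution function gives
\begin{equation}\label{Tail}
\tau\big(|y|^\alpha1_{(M,\infty)}(|y|)\big)\le\frac{N}{1-\alpha}\,M^{\alpha-1}\qquad\mbox{for }0<\alpha<1\le M .
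\end{equation}
Also $\tau\{1<|y|\le4\}\ge N/4$. Replacing $T$ by $-T$ if necessary, we may assume that $e=1_{(1,4]}(y)$ has trace at least $N/8$.

Let $Y=\frac1{16}|y|^{1/4}1_{(1,\infty)}(|y|)$. By \eqref{Tail}, $\|Y\|_2^2\le N/128$. Lemma \ref{Weights} provides a weight $D\ge Y$ with $\tau\{D>1\}\le N/32$. The projection $v=e\wedge1_{\{1\}}(D)$ then satisfies
$$Dv=v\qquad\mbox{and}\qquad N/16\le\tau(v)\le N .$$
Let $\phi$ be given by Proposition \ref{Corr}, for a value of $\varepsilon$ fixed below. Since $f\ge0$,
\begin{equation}\label{Upper}
\tau(\phi y)=\tau\big((T\phi)f\big)\le\frac{2K}\varepsilon\|f\|_1 .
\end{equation}

For a lower bound, take $M\ge4$ and write $y=y_0+y_1$ with $y_1=y\,1_{(M,\infty)}(|y|)$. As $v\le e$, we have $\tau(vy_0)\ge\tau(v)$. Thus Proposition \ref{Corr} iii) gives
$$\tau(\phi y_0)\ge\tfrac14\tau(v)-M\|\phi-\tfrac14v\|_1\ge N/64-M\varepsilon N .$$
Next, $\1+Y\le2D$ implies $D^{-1}\le2(\1+Y)^{-1}$. By Proposition \ref{Corr} i) and \eqref{Tail},
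\begin{align*}
|\tau(\phi y_1)|&\le\tfrac14\tau\big(D^{-1}|y_1|\big)\le\tfrac12\tau\big((\1+Y)^{-1}|y_1|\big)\\
&\le8\,\tau\big(|y|^{3/4}1_{(M,\infty)}(|y|)\big)\le32NM^{-1/4}.
\end{align*}
With $M=2^{52}$ and $\varepsilon=2^{-60}$ we obtain $\tau(\phi y)\ge N/128$. Comparison with \eqref{Upper} completes the proof. \fin

\demof{Theorem A1} Write $T=T_1+iT_2$, where $T_1=(T+T^\dag)/2$ and $T_2=(T-T^\dag)/2i$. These operators are hermitian, take values in $L_2^\circ$ and have norm at most $c$. By \eqref{Quad} they satisfy \eqref{Loc} with the same constants. According to Proposition \ref{MaxP}, the contractions $T_j/(3Bc)$ satisfy \eqref{Max}. Now apply Theorem A2 and the quasi-triangle inequality in $L_{1,\infty}$. \fin

\begin{remark}
Several known theorems are special cases. Given a filtration with conditional expectations $(\mathsf E_k)_{k\ge0}$, take $R_k=\mathsf E_{\max\{k,0\}}$ and $T=\sum_{k\ge1}\pm(\mathsf E_k-\mathsf E_{k-1})$. Then
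$$\osc_k(Tx)=\osc_k(x)\le3R_k|x|^2+2R_{k-1}|x|^2,$$
and we recover Randrianantoanina's theorem on martingale transforms \cite{Ra}. Similarly, Mei's variance inequalities \cite{Me} and Lemma \ref{Means} give \eqref{Loc} for Mikhlin-type Schur multipliers on the real line. This yields another proof of the one-dimensional case of \cite{Ti}, which includes the triangular truncation.
\end{remark}

\section{\bf Applications --- Noncommutative spaces}

\subsection{Euclidean models}

Let $\mathrm B_k\subset\R^n$ be the ball of radius $2^{-k}$ centered at the origin. The following lemma is a form of the classical sharp function estimate \cite{CF,KW} which keeps track of the tails.

\begin{lemma}\label{Euclid}
Let $\HH$ be a Hilbert space and $0<\delta\le1$. Let $K=\sum_{l\in\Z}K_l$ be a finite sum of integral operators with kernels $K_l(s,r)\in\mathcal B(\HH)$. Assume that
\begin{itemize}
\item[i)] $\displaystyle\int_{\R^n}\Big(\|K_l(s,r)\|^2+4^{-l}\|\nabla_sK_l(s,r)\|^2\Big)\big(1+2^l|s-r|\big)^{n+\delta}dr\le2^{ln}$ for all $s,l$,
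\item[ii)] each partial sum $\sum_{l>k}K_l$ is a contraction on $L_2(\R^n;\HH)$.
\end{itemize}
Then every bounded $u:\R^n\to\HH$ satisfies
$$\min_{z\in\HH}\mean{\mathrm B_k}\|Ku-z\|^2\le C_{n,\delta}\sum_{j\ge0}2^{-\delta j}\mean{\mathrm B_{k-j}}\|u\|^2 .$$
\end{lemma}

\dem By scaling we may take $k=0$. Let $N^2=\int\|u(r)\|^2(1+|r|)^{-n-\delta}dr$, which is dominated by the right side, and let $|s|<1$. For $l\le0$ we have $1+2^l|s-r|\ge2^{l-1}(1+|r|)$. So i) and the Cauchy-Schwarz inequality give
$$\|\nabla K_lu(s)\|\lesssim2^{l(1-\delta/2)}N .$$
Hence $\sum_{l\le0}K_lu$ stays within $O(N)$ of its value at the origin, which we take as $z$. For $l>0$ and $|r|\ge2$ we have $1+2^l|s-r|\ge2^l(1+|r|)/3$, so
$$\|K_l(u1_{\{|r|\ge2\}})(s)\|\lesssim2^{-l\delta/2}N .$$
This is summable over $l>0$. By ii), the remaining term $\sum_{l>0}K_l(u1_{\{|r|<2\}})$ has $L_2$ norm $O(N)$. \fin

In the next two paragraphs there will be a linear map $x\mapsto u_x$, from a dense subspace of $L_2$ into the bounded functions $\R^n\to\M$, such that
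\begin{equation}\label{Model}
R_kx=\mean{\mathrm B_k}u_x\qquad\mbox{and}\qquad R_k|x|^2=\mean{\mathrm B_k}|u_x|^2 .
\end{equation}
Let $\M$ act on $\HH=L_2$ by left multiplication. For $\zeta\in\HH$, \eqref{Model} gives
$$\big\langle(R_k|x|^2-|R_kx|^2)\zeta,\zeta\big\rangle=\min_{z\in\HH}\mean{\mathrm B_k}\|u_x\zeta-z\|^2 .$$
By Jensen's inequality, $\|(R_kx-R_{k-1}x)\zeta\|^2$ is at most $2^n$ times the same quantity for $\mathrm B_{k-1}$. Therefore an operator $S$ satisfies \eqref{Loc} with $\rho=2^{-\delta}$ provided that
\begin{equation}\label{Inter}
u_{Sx}\,\zeta=K(u_x\zeta)
\end{equation}
for a fixed multiple of some $K$ as in Lemma \ref{Euclid}. The operator $K$ may depend on $x$.

\subsection{Group von Neumann algebras}

\demof{Theorem B1} The set $\{b=0\}$ is a subgroup. Subtracting a multiple of the conditional expectation onto its algebra, we may assume that $m$ vanishes on it. Define
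$$R_k\lambda(g)=r_k(g)\lambda(g),\qquad r_k(g)=\mean{\mathrm B_k}e^{2\pi i\langle b(g),s\rangle}ds .$$
The number $r_k(g)$ depends only on $|b(g)|$, and $|b(g^{-1}h)|=|b(h)-b(g)|$. Thus
$$r_k(g^{-1}h)=\mean{\mathrm B_k}e^{2\pi i\langle b(h)-b(g),s\rangle}ds .$$
So $r_k$ is positive definite and $(R_k)$ is a trace preserving averaging family. The space $L_2^\circ$ contains $\lambda(g)$ whenever $b(g)\ne0$. The same identity shows that \eqref{Model} holds for trigonometric polynomials, with
$$u_x(s)=\sum_g\widehat x(g)\,e^{2\pi i\langle b(g),s\rangle}\lambda(g).$$

Let $T$ be the multiplier with symbol $\overline m$. Then $T$ and $T^\dag$ take values in $L_2^\circ$. Off $\{b=0\}$ their symbols have the form $\tilde m\circ b$, with $\tilde m=\overline{m_1}$ and $\tilde m=m_2$ respectively. Let $K_l$ be the Euclidean Fourier multiplier with symbol $\tilde m\chi_l$. For a given polynomial $x$, \eqref{Inter} holds with $K=\sum_{|l|\le L}K_l$ and $L$ large. Up to a constant independent of $L$, both conditions of Lemma \ref{Euclid} follow from Plancherel's theorem, with $\delta=\min\{1,2\nu-n\}$. Theorem A1 gives the weak type of $T^*$, whose symbol is $m$. \fin

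\subsection{Quantum Euclidean spaces}

Recall from \cite{GJP} that $\R^n$ acts on $\RR$ by trace preserving automorphisms $\sigma_s\lambda_\Theta(\xi)=e^{2\pi i\langle s,\xi\rangle}\lambda_\Theta(\xi)$, whose generators are the derivations $\partial_\Theta$. Recall also that $x\mapsto\widehat x$ identifies $L_2(\RR)$ with $L_2(\R^n)$.

\demof{Theorem B2} Let $R_k$ be the average of $\sigma_s$ over $s\in\mathrm B_k$. This is an averaging family with $L_2^\circ=L_2$, and \eqref{Model} holds on $\RR\cap L_2$ with $u_x(s)=\sigma_s(x)$.

Let $T=\Psi_a$. Redefine $\chi_0=1-\sum_{l>0}\chi_l$ and put $T_l=\Psi_{a\chi_l}$ for $l\ge0$. Each $T_l$ is the composition of $T$ with a Fourier multiplier. Hence all finite sums of the $T_l$ have norm at most $\|T\|$ on $L_2$, and $\sum T_l=T$, $\sum T_l^*=T^*$ strongly. Moreover
$$T_lx=\int_{\R^n}k_l(z)\sigma_z(x)\,dz,\qquad k_l(z)=\int_{\R^n}a(\xi)\chi_l(\xi)e^{-2\pi i\langle z,\xi\rangle}d\xi,$$
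and integration by parts gives
\begin{equation}\label{Kernel}
\|k_l(z)\|+2^{-l}\|\nabla_zk_l(z)\|+2^{-l}\|\partial_\Theta k_l(z)\|\lesssim2^{ln}(1+2^l|z|)^{-n-1}.
\end{equation}
The adjoint $T_l^*$ has the same form with kernel $\sigma_z(k_l(-z))^*$, which also satisfies \eqref{Kernel}. In either case, the partial sums satisfy \eqref{Inter} with
$$K_l(s,r)=\sigma_s\big(k_l(r-s)\big).$$
By \eqref{Kernel}, condition i) of Lemma \ref{Euclid} holds with $\delta=1$, up to a constant.

For condition ii) we argue as in \cite[Lemma 4.6]{JMPX}. Let $Sx=\int k(z)\sigma_z(x)\,dz$ with $k$ integrable, and let $K$ have kernel $\sigma_s(k(r-s))$. Conjugation by the unitary $w(s)\mapsto\sigma_s(w(s))$ of $L_2(\R^n;L_2)$ turns $K$ into
$$w\mapsto\int_{\R^n}k(z)\sigma_z\big(w(\cdot+z)\big)\,dz .$$
After a Fourier transform this becomes $\widehat w(\xi)\mapsto S\big(\widehat w(\xi)\lambda_\Theta(\xi)\big)\lambda_\Theta(\xi)^*$. Therefore $\|K\|\le\|S\|_{2\to2}$, as required.

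Passing to strong limits, $T$ and $T^*$ satisfy \eqref{Loc}. The same argument applies to $T^\dag$ and $(T^\dag)^*=(T^*)^\dag$. Now use Theorem A1 for $T$ and for $T^*$. \fin

\subsection{Markov semigroups}

Take $R_k=P_{2^{-k}}$, so that $L_2^\circ=(\ker A)^\perp$. The subordination formula
$$P_t=\frac t{2\sqrt\pi}\int_0^\infty e^{-t^2/4u}e^{-uA}\,\frac{du}{u^{3/2}}$$
shows that $(s/t)P_t-P_s$ is completely positive for $s\ge t$. By Lemma \ref{Means}, $\osc_k\le3V_{2^{-k}}$. Theorem B3 will follow from an estimate for singular integrals in the time variable.

\begin{lemma}\label{Time}
Assume \eqref{Cur}. Let $\kappa\in L_1(\R_+)$ satisfy $|\kappa(s)|\le1/s$, and assume that its Laplace transform is bounded by $1$ on $\operatorname{Re}z\ge0$. Then $T=\int_0^\infty\kappa(s)P_s\,ds$ satisfies
$$V_t(Tx)\le C\sum_{j\ge0}2^{-j/2}P_{2^jt}|x|^2$$
with an absolute constant $C$.
\end{lemma}

\dem Fix $w\in\M_+$ and consider the continuous Hilbertian seminorms on $L_2$
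$$\|x\|_{(t)}^2=\tau\big(wP_t|x|^2\big),\qquad[x]_t^2=\tau\big(wV_t(x)\big)\le\|x\|_{(t)}^2 .$$
We have $\|P_sx\|_{(t)}^2\le\|x\|_{(s+t)}^2\le(1+s/t)\|x\|_{(t)}^2$. So $(e^{-s/t}P_s)_{s\ge0}$ is a contraction semigroup for $\|\cdot\|_{(t)}$. By von Neumann's inequality \cite{SF}, the integral of $\kappa$ against a Hilbert space contraction semigroup is bounded by the supremum of its Laplace transform. Hence
\begin{equation}\label{Near}
\Big\|\int_0^\infty\kappa(s)e^{-s/t}P_sx\,ds\Big\|_{(t)}\le\|x\|_{(t)} .
\end{equation}
Next, telescoping and \eqref{Cur} give, for every integer $N\ge1$,
$$P_{Nt}|x|^2\ge V_{Nt}(x)=\sum_{i=0}^{N-1}P_{it}V_t\big(P_{(N-1-i)t}x\big)\ge NV_t\big(P_{(N-1)t}x\big).$$
Apply this to $P_{s-(N-1)t}x$ with $N=\lfloor s/t\rfloor+1$ to get $[P_sx]_t^2\le\min\{1,t/s\}\|x\|_{(s+t)}^2$. Since $|\kappa(s)|(1-e^{-s/t})\le\min\{1/t,1/s\}$, it follows that
$$\Big[\int_0^\infty\kappa(s)(1-e^{-s/t})P_sx\,ds\Big]_t\lesssim\int_t^\infty\Big(\frac tr\Big)^{\frac12}\|x\|_{(r)}\frac{dr}r\lesssim\sum_{j\ge0}2^{-j/2}\|x\|_{(2^jt)} .$$
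Combine this with \eqref{Near} and use the Cauchy-Schwarz inequality. The lemma follows because $w$ is arbitrary. \fin

\demof{Theorem B3} Let $J$ be the projection onto $L_2^\circ$. If $h\in\ker A$, then $V_t(h)$ is positive with zero trace, so it vanishes. Hence $V_t(Jx)=V_t(x)$ for all $x$. Lemma \ref{Time} applies to both $\kappa$ and $\overline\kappa$, so $JT$ and $(JT)^\dag$ satisfy \eqref{Loc}. For $0<\epsilon\le1$ put
$$\kappa_\epsilon(s)=\frac{\epsilon^\epsilon s^{\epsilon+2i\gamma-1}e^{-\epsilon s}}{\Gamma(\epsilon+2i\gamma)},$$
whose Laplace transform is $\epsilon^\epsilon(z+\epsilon)^{-\epsilon-2i\gamma}$. This function is bounded by $e^{\pi|\gamma|}$ on $\operatorname{Re}z\ge0$, and $|\kappa_\epsilon(s)|\le C_\gamma/s$. The corresponding operators $JT_\epsilon$ converge strongly to $A^{-i\gamma}$ as $\epsilon\to0$. Theorem A1 gives the weak type of its adjoint $A^{i\gamma}$.

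It remains to check \eqref{Cur} when $P_t\lambda(g)=p_t(g)\lambda(g)$. The kernel
$$q_t(g,h)=p_t(g^{-1}h)-p_t(g)p_t(h)$$
is positive definite. Hence so is $q_sq_t$, and
$$P_sV_t(x)-V_t(P_sx)=\sum_{g,h}q_s(g,h)q_t(g,h)\,\overline{\widehat x(g)}\,\widehat x(h)\,\lambda(g)^*\lambda(h)\ge0 .$$
This completes the proof. \fin

\section{\bf Operator-valued theory}

We finally prove Theorem C. Let $\varphi=\int\otimes\,\tau$ be the trace of $L_\infty(\R^n)\bar\otimes\M$. We use the decomposition of Cadilhac, Conde-Alonso and Parcet \cite{CCP}, whose bad terms need not be summable in $L_1$. Expansions of the kernel into indicator functions, and sums over several stopping ancestors, are also used in \cite{HWWX}. Here the indicators are those of the level sets of the kernel, and the bad terms are grouped according to the density of these sets. No translation invariance is involved.

\subsection{The decomposition}

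Let $f\ge0$ be a compactly supported dyadic step function with values in $\M\cap L_1(\M)$, and fix $\lambda>0$. For a dyadic cube $Q$, let $\widehat Q$ be its parent and $f_Q$ the mean of $f$ on $Q$. Choose a generation of cubes so large that $f_Q\le\lambda\1$ on all of them, and put $q_Q=\1$ for these. From now on $Q$ runs over the smaller dyadic cubes, for which Cuculescu's projections \cite{Cu} are
$$p_Q=1_{(\lambda,\infty)}\big(q_{\widehat Q}f_Qq_{\widehat Q}\big),\qquad q_Q=q_{\widehat Q}-p_Q .$$
Only finitely many $p_Q$ are nonzero, and those of nested cubes are orthogonal. We have
\begin{equation}\label{Cuc}
p_Qf_Qq_Q=0,\qquad\lambda p_Q\le p_Qf_Qp_Q,\qquad q_{\widehat Q}f_Qq_{\widehat Q}\le2^n\lambda\1 ,
\end{equation}
where the last bound follows from $f_Q\le2^nf_{\widehat Q}$. Define measures
$$d\mu_Q(y)=\tau\big(p_Q(f(y)+\lambda\1)\big)1_Q(y)\,dy .$$
Orthogonality and \eqref{Cuc} give
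\begin{equation}\label{Mass}
\lambda\sum_Q|Q|\tau(p_Q)\le\|f\|_1\qquad\mbox{and}\qquad\sum_Q\mu_Q(Q)\le2\|f\|_1 .
\end{equation}
With $q(y)=\bigwedge_{Q\ni y}q_Q$, telescoping gives $f=g+\sum_Qb_Q$, where
$$g=qfq+\sum_Qp_Qf_Qp_Q1_Q,\qquad b_Q=\big(q_{\widehat Q}fq_{\widehat Q}-q_Qfq_Q-p_Qf_Qp_Q\big)1_Q .$$
Here $0\le g\le2^n\lambda\1$ and $\|g\|_1=\|f\|_1$, while $\int b_Q=0$ and $p_Q^\perp b_Qp_Q^\perp=0$.

\subsection{Level sets}

\begin{lemma}\label{Level}
Let $\F$ be a family of cubes which contains all the dyadic subcubes of its members. If $u$ is a scalar function integrable on each of them, then
$$\Big\|\sum_{Q\in\F}\int u\,b_Q\Big\|_{L_1(\M)}\le C_n\sum_{Q\in\F}\frac1{|Q|}\int_Q\int_Q|u(y)-u(y')|\,dy'\,d\mu_Q(y).$$
\end{lemma}

\dem We may assume that $u$ is real. Since $b_Q$ has mean zero,
$$\int u\,b_Q=\int_\R\Big(\int_{\{u>t\}}b_Q\Big)dt,\qquad|u(y)-u(y')|=\int_\R\big|1_{\{u>t\}}(y)-1_{\{u>t\}}(y')\big|\,dt .$$
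So it suffices to treat $u=1_E$. Split $\F$ into the family $\GG$ of cubes with $|E\cap Q|\le|Q|/2$ and its complement. On the complement we use $\int_Eb_Q=-\int_{E^c}b_Q$ and argue with $E^c$ in the same way. For $Q\in\GG$, the corresponding term on the right side of the lemma is at least $\mu_Q(E)/2$. It therefore suffices to prove
\begin{equation}\label{Goal}
\Big\|\sum_{Q\in\GG}\int_Eb_Q\Big\|_1\le C_n\sum_{Q\in\GG}\mu_Q(E),
\end{equation}
knowing only that $E$ has density at most $\frac12$ in the cubes of $\GG$ and at least $\frac12$ in those of $\F\setminus\GG$.

By \eqref{Cuc}, the term $p_Qf_Qp_Q$ of $b_Q$ contributes at most $2^n\mu_Q(E)$. For the other terms, consider the cubes $S\in\F\setminus\GG$ with $\widehat S\in\GG$. Let $\mathcal C(S)$ be the longest chain of consecutive ancestors of $S$ which starts at $\widehat S$ and lies in $\GG$. For fixed $Q\in\GG$, the cubes $S$ with $Q\in\mathcal C(S)$ are the maximal subcubes of $Q$ not in $\GG$. They are disjoint, and by Lebesgue's density theorem they cover $E\cap Q$ up to a null set. Put
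$$F_S=\int_{E\cap S}f\qquad\mbox{and}\qquad\pi_S=\sum_{Q\in\mathcal C(S)}p_Q .$$
Telescoping along each chain, we obtain
$$\sum_{Q\in\GG}\int_{E\cap Q}\big(q_{\widehat Q}fq_{\widehat Q}-q_Qfq_Q\big)=\sum_S\big(\pi_SF_S\pi_S+\pi_SF_Sq_{\widehat S}+q_{\widehat S}F_S\pi_S\big).$$
Since $E$ has density at least $\frac12$ in $S$, \eqref{Cuc} gives
$$q_{\widehat S}F_Sq_{\widehat S}\le2^n\lambda|S|\1\le2^{n+1}\lambda|E\cap S|\1 .$$
By H\"older's inequality,
\begin{align*}
2\|\pi_SF_Sq_{\widehat S}\|_1&\le2\|\pi_S\|_2\,\|\pi_SF_S^{1/2}\|_2\,\|F_S^{1/2}q_{\widehat S}\|_\infty\\
&\le\tau(\pi_SF_S)+2^{n+1}\lambda|E\cap S|\,\tau(\pi_S).
\end{align*}
Thus the term indexed by $S$ has $L_1$ norm at most $2^{n+1}\sum_{Q\in\mathcal C(S)}\mu_Q(E\cap S)$. Summing over $S$ gives \eqref{Goal}. \fin

\demof{Theorem C} We write $T$ for $T\otimes id$ and normalize $\|T\|_{2\to2}+H\le1$. By linearity and approximation in $L_1\cap L_2$, it suffices to consider $f$ as above. First,
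$$\varphi\{|Tg|>\lambda\}\le\lambda^{-2}\|g\|_2^2\le2^n\|f\|_1/\lambda .$$
Let $Q^*$ be the concentric dilate $5\sqrt n\,Q$, and define a projection $\zeta$ by
$$\zeta(x)^\perp=\bigvee_{Q:\,x\in Q^*}p_Q .$$
By \eqref{Mass}, $\varphi(\zeta^\perp)\le C_n\|f\|_1/\lambda$. If $x\in Q^*$ then $\zeta(x)\le p_Q^\perp$. Since the kernel is scalar, $T$ commutes with multiplication by $p_Q^\perp$, and so $\zeta(x)Tb_Q(x)\zeta(x)=0$. With $b=\sum_Qb_Q$ and $\F_x=\{Q:x\notin Q^*\}$, we get for a.e.\ $x$
$$\zeta(x)Tb(x)\zeta(x)=\zeta(x)\Big(\sum_{Q\in\F_x}\int k(x,y)b_Q(y)\,dy\Big)\zeta(x).$$
The family $\F_x$ contains the subcubes of its members, so Lemma \ref{Level} applies with $u=k(x,\cdot)$. If $x\notin Q^*$ and $y,y'\in Q$, then $|x-y|\ge2|y-y'|$. Integrating in $x$ and using H\"ormander's condition and \eqref{Mass}, we find
$$\|\zeta\,Tb\,\zeta\|_1\le C_n\sum_Q\frac1{|Q|}\int_Q\int_Q\int_{(Q^*)^c}|k(x,y)-k(x,y')|\,dx\,dy'\,d\mu_Q(y)\le2C_n\|f\|_1 .$$
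The support of $|Tb-\zeta\,Tb\,\zeta|$ has trace at most $2\varphi(\zeta^\perp)$. Therefore
$$\varphi\{|Tf|>2\lambda\}\le\varphi\{|Tg|>\lambda\}+2\varphi(\zeta^\perp)+\frac1\lambda\|\zeta\,Tb\,\zeta\|_1\le\frac{C_n'}\lambda\|f\|_1 .$$
This is the assertion. \fin

\begin{thebibliography}{99}

\bibitem{BB} J. Bourgain and H. Brezis, On the equation $\operatorname{div}Y=f$ and application to control of phases. J. Amer. Math. Soc. \textbf{16} (2003), 393-426.

\bibitem{Ca} L. Cadilhac, Weak boundedness of Calder\'on-Zygmund operators on noncommutative $L_1$-spaces. J. Funct. Anal. \textbf{274} (2018), 769-796.

\bibitem{CCP} L. Cadilhac, J.M. Conde-Alonso and J. Parcet, Spectral multipliers in group algebras and noncommutative Calder\'on-Zygmund theory. J. Math. Pures Appl. \textbf{163} (2022), 450-472.

\bibitem{CJLL} R. Chen, R. Jiang, B. Li and H.-Q. Li, The Coulhon-Duong conjecture for the Riesz transform on complete Riemannian manifolds. arXiv:2609.23503.

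\bibitem{CF} A. C\'ordoba and C. Fefferman, A weighted norm inequality for singular integrals. Studia Math. \textbf{57} (1976), 97-101.

\bibitem{Cu} I. Cuculescu, Martingales on von Neumann algebras. J. Multivariate Anal. \textbf{1} (1971), 17-27.

\bibitem{DO} A.M. Davie and B. {\O}ksendal, Analytic capacity and differentiability properties of finely harmonic functions. Acta Math. \textbf{149} (1982), 127-152.

\bibitem{FK} T. Fack and H. Kosaki, Generalized $s$-numbers of $\tau$-measurable operators. Pacific J. Math. \textbf{123} (1986), 269-300.

\bibitem{FMS} T. Ferguson, T. Mei and B. Simanek, $H^\infty$ calculus for semigroup generators on BMO. Adv. Math. \textbf{347} (2019), 408-441.

\bibitem{GJP} A.M. Gonz\'alez-P\'erez, M. Junge and J. Parcet, Singular integrals in quantum Euclidean spaces. Mem. Amer. Math. Soc. \textbf{272} (2021). arXiv:1705.01081.

\bibitem{HWWX} G. Hong, L. Wang, X. Wang and B. Xu, Noncommutative maximal weak type $(1,1)$ estimates for convolution operators under $L_1$-H\"ormander conditions. arXiv:2610.25761.

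\bibitem{Jo} P.W. Jones, $L^\infty$ estimates for the $\bar\partial$ problem in a half-plane. Acta Math. \textbf{150} (1983), 137-152.

\bibitem{JM} M. Junge and T. Mei, BMO spaces associated with semigroups of operators. Math. Ann. \textbf{352} (2012), 691-743.

\bibitem{JMP} M. Junge, T. Mei and J. Parcet, Smooth Fourier multipliers on group von Neumann algebras. Geom. Funct. Anal. \textbf{24} (2014), 1913-1980.

\bibitem{JMPX} M. Junge, T. Mei, J. Parcet and R. Xia, Algebraic Calder\'on-Zygmund theory. arXiv:1907.07375.

\bibitem{KW} D.S. Kurtz and R.L. Wheeden, Results on weighted norm inequalities for multipliers. Trans. Amer. Math. Soc. \textbf{255} (1979), 343-362.

\bibitem{LX} X. Lai and L. Xu, Noncommutative weak type $(1,1)$ estimates for Calder\'on-Zygmund operators with a class of $L_1$-integral conditions. arXiv:2512.06843.

\bibitem{LP} F. Lust-Piquard, A Grothendieck factorization theorem on 2-convex Schatten spaces. Israel J. Math. \textbf{79} (1992), 331-365.

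\bibitem{Me} T. Mei, An interpretation of the BMO boundedness of H\"ormander-Mikhlin multipliers. arXiv:2611.08192.

\bibitem{OSS} Ouyang, Spector and Stockdale, A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform. Preprint, 2026.

\bibitem{Pa} J. Parcet, Pseudo-localization of singular integrals and noncommutative Calder\'on-Zygmund theory. J. Funct. Anal. \textbf{256} (2009), 509-593.

\bibitem{PX} G. Pisier and Q. Xu, Non-commutative $L_p$-spaces. Handbook of the Geometry of Banach Spaces II. North-Holland (2003), 1459-1517.

\bibitem{Ra} N. Randrianantoanina, Non-commutative martingale transforms. J. Funct. Anal. \textbf{194} (2002), 181-212.

\bibitem{RdF} J.L. Rubio de Francia, Factorization theory and $A_p$ weights. Amer. J. Math. \textbf{106} (1984), 533-547.

\bibitem{SF} B. Sz.-Nagy and C. Foias, Harmonic Analysis of Operators on Hilbert Space. North-Holland, 1970.

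\bibitem{Ti} Y. Tian, Weak $(1,1)$ Schur multipliers and the H\"ormander-Mikhlin-Schur theorem. arXiv:2610.20339.

\end{thebibliography}

\end{document}
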